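\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{probi}[thmi]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{remi}{Remark}

\newcommand{\dist}{\mathsf d}
\newcommand{\Move}{\mathsf{Move}}
\newcommand{\Short}{\mathsf{Short}}
\newcommand{\slack}{\operatorname{slack}}
\newcommand{\reals}{\mathbb R}
\newcommand{\FF}{\mathbb F_3}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The word problem in hierarchically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $\alpha>0$, the word problem in any hierarchically hyperbolic group can be solved in time $O(n^{2+\alpha})$ and linear space. This answers a question of Sisto; the general bounds previously available were at least exponential. The result holds for every group acting properly and coboundedly on an injective metric space, and the algorithm also finds a representative whose length is within a bounded factor of the shortest one.

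The injective metric need not be computable, so the algorithm can know it only approximately. The main ingredient of the proof is a procedure which corrects the resulting errors each time one passes to a larger scale.

We also show that the exponent $2$ cannot be lowered for this class of groups, unless the randomized Strong Exponential Time Hypothesis fails.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Dehn solved the word problem in a surface group by shortening a word a few letters at a time. His method works in every hyperbolic group, where it takes linear time \cite{DA85,ECH92}. It fails already in $\mathbb Z^2$, where a large loop can look geodesic near each of its points. One is thus led to ask how efficiently words can be shortened in groups which contain flats but are otherwise negatively curved.

The usual tool is an automatic structure, which yields a quadratic-time algorithm \cite{ECH92}. Such structures were found by Mosher for mapping class groups \cite{Mos95}, by Niblo--Reeves for cocompactly cubulated groups \cite{NR98}, and by Chalopin--Chepoi--Genevois--Hirai--Osajda for Helly groups \cite{CCGHO}. For mapping class groups, Bell--Schleimer have since reached time $O(n\log^3n)$ \cite{BS25}. Each of these results starts from an exact combinatorial model of the group.

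In this paper, we treat groups for which only a coarse model is available. Our main examples are the \emph{hierarchically hyperbolic groups} (HHGs) of Behrstock--Hagen--Sisto \cite{BHS17,BHS19}. They include mapping class groups, their quotients by suitable powers of Dehn twists \cite{BHMS}, compact special groups, and many $3$--manifold groups and Artin groups.

\subsection*{The word problem}
Every HHG has a quadratic isoperimetric function \cite{Bow13,BHS19}, so its word problem is in $\mathsf{NP}$. Haettel--Hoda--Petyt proved that HHGs are semihyperbolic \cite{HHP23}; see also \cite{DMS23}. These facts give deterministic algorithms by exhaustive search, and we know of no general bound in the literature that is better than exponential. Nor can one hope to deduce a fast algorithm from biautomaticity, since Hughes--Valiunas constructed an HHG which is not biautomatic \cite{HV24}. In his survey of the subject, Sisto asked how quickly the word problem in an HHG can be solved \cite[Question 5.1]{Sis25}.

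We work in a larger class. A group is \emph{coarsely injective} if it acts properly and coboundedly by isometries on an injective metric space. Every HHG is coarsely injective, by a theorem of Haettel--Hoda--Petyt \cite{HHP23} which rests on the cubulation of hulls from \cite{BHS21}.

\begin{thmi}[Shortening Theorem]\label{thmi:main}
Let $G$ be a coarsely injective group, let $S$ be a finite generating set, and let $\alpha>0$. Then there are a constant $K$ and a deterministic multitape Turing machine with the following property. Given a word of length $n$ over $S^{\pm1}$, representing $g\in G$, the machine outputs a word of length at most $K|g|_S$ representing $g$. It uses time $O(n^{2+\alpha})$ and space $O(n)$.
\end{thmi}

The output is empty exactly when $g=1$, so we obtain:

\begin{cori}[Word problem in HHGs]\label{cori:hhg}
Let $G$ be a hierarchically hyperbolic group, or any finitely generated subgroup of a coarsely injective group. For every $\alpha>0$, the word problem in $G$ is solvable in deterministic time $O(n^{2+\alpha})$ and linear space.
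\end{cori}

Sisto also asked about the conjugacy problem \cite[Question 5.2]{Sis25}, for which a doubly exponential bound is given in \cite{HHP23}. Combining Theorem~\ref{thmi:main} with the usual argument for semihyperbolic groups \cite{AB95} gives the following.

\begin{cori}[Conjugacy problem]\label{cori:conj}
The conjugacy problem in a coarsely injective group is solvable in time $2^{O(n)}$. It is also solvable in space $O(n^2)$.
\end{cori}

\begin{remi}
The machine in Theorem~\ref{thmi:main} contains a finite table which depends on $G$ and $\alpha$. As is usual for the word problem, the group is fixed. We do not claim that the table can be computed from a presentation.
\end{remi}

\subsection*{Optimality of the exponent}
In view of \cite{BS25}, one might expect all HHGs to have a nearly linear word problem. A standard hypothesis from complexity theory, recalled in Section~\ref{sec:lower}, rules this out.

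\begin{thmi}[Conditional lower bound]\label{thmi:lower}
There is a hierarchically hyperbolic group $\Gamma$, acting freely and cocompactly on a product of two trees, with the following property. If the word problem in $\Gamma$ is solvable in time $O(n^{2-\beta})$ for some $\beta>0$, then the randomized Strong Exponential Time Hypothesis is false.
\end{thmi}

Under this hypothesis, then, the optimal exponent in Sisto's question is $2$. Our method leaves the following open.

\begin{probi}
Can one take $\alpha=0$ in Theorem~\ref{thmi:main}? Does the theorem hold for CAT(0) groups?
\end{probi}

\subsection*{Sketch of the proof of the Shortening Theorem}
An injective space has a convex-like bicombing, along which any loop can be contracted. The difficulty is that an algorithm has no access to it. For example, $\mathbb Z^2$ acts on the plane equipped with a copy of the $\ell^\infty$ norm rotated through an arbitrary, possibly noncomputable, angle. We can store approximate information about one large ball, but then each step of a computation makes a small error. In the presence of flats these errors need not die out.

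We describe a point $p$ by the values $f(p)$ of all distance functions $f=\dist(\cdot,y)$. A \emph{move} from $p$ towards $z$ pushes each value $f(p)$ towards $f(z)$ at unit speed, except that it does not increase $f(p)$ when the gap is below a prescribed threshold. Injectivity says that these demands can all be met at once, up to a small error.

A move has two kinds of error. The threshold is only respected roughly, while the speed is accurate to within a tiny constant $\eps$. Suppose that we can compute moves at scale $r$. We build a move at scale $Mr$ by concatenating $M$ of them. The speed error is then still $\eps$. The threshold error is a bounded multiple of $r$, which is negligible at the new scale. So neither error grows, and the construction can be iterated.

For this to work, a move at scale $r$ must be aimed at a target lying at distance about $Mr$. We keep a path to the target, called a \emph{rope}, and send a second point along it on a leash. The trail of this point is a new rope which lies closer to the hull of its ends. Once the rope is close to the hull, the leash points back towards the far end, and this supplies the required direction. Altogether, one computation at scale $Mr$ needs at most $10^6M^2$ computations at scale $r$. Taking $M$ large gives Theorem~\ref{thmi:main}.

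Several of these ideas have precedents. Restoring accuracy by thresholding, and doing so at a hierarchy of scales, goes back to work of von Neumann \cite{vN56} and G\'acs \cite{Gac86} on computation with unreliable components. Our moves are coarse relatives of the steps of the normal paths in \cite{NR98,CCGHO}. The leash is a version of the play operator from the theory of hysteresis \cite{KP89}.

\subsection*{Outline}
In Section~\ref{sec:background}, we recall injective spaces and fix a generating set. In Section~\ref{sec:moves}, we define moves and construct them at the smallest scale. Section~\ref{sec:ropes} is about ropes. Section~\ref{sec:main} contains the induction on scales and the proofs of Theorem~\ref{thmi:main} and its corollaries. Theorem~\ref{thmi:lower} is proved in Section~\ref{sec:lower}, which is independent of Sections \ref{sec:moves}--\ref{sec:main}.

\section{Background}\label{sec:background}

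\subsection{Injective spaces}
A metric space $(X,\dist_X)$ is \emph{injective} if the following holds for every family of points $x_i\in X$ and real numbers $\rho_i$. If $\rho_i+\rho_j\geq\dist_X(x_i,x_j)$ for all $i,j$, then some $x\in X$ satisfies $\dist_X(x,x_i)\leq\rho_i$ for all $i$. (The case $i=j$ forces $\rho_i\geq0$.) Injective spaces are geodesic; see \cite{Lan13}.

An isometric action of $G$ on $X$ is \emph{proper} if $\{g\in G:\dist_X(o,go)\leq t\}$ is finite for all $o\in X$ and $t\geq0$. It is \emph{cobounded} if some bounded neighborhood of an orbit is all of $X$.

We will not need the definition of an HHG, for which see \cite{BHS19}. We use only the following.

\begin{thm}[{\cite[Theorem A, Proposition 1.1, Lemma 3.10]{HHP23}}]\label{thm:hhp}
Every hierarchically hyperbolic group acts properly and coboundedly by isometries on an injective metric space.
\end{thm}

The metric in Theorem~\ref{thm:hhp} is constructed using the approximation of intervals by CAT(0) cube complexes, which is a case of \cite[Theorem 2.1]{BHS21}.

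\subsection{Generators and test functions}
Until the end of Section~\ref{sec:main}, fix a proper cobounded action of $G$ on an injective space $X$, and a basepoint $o\in X$.

\begin{notation}[Constants]\label{not:constants}
Fix an integer $M\geq100$, and let $\eps=10^{-4}M^{-1}$. Rescaling the metric preserves injectivity, so we may assume that every point of $X$ is within $\eps/2$ of the orbit $Go$. Define a left-invariant pseudometric on $G$ by $\dist(g,h)=\dist_X(go,ho)$, and let
$$A=\{g\in G:\dist(1,g)\leq1+\eps\}.$$
The set $A$ is finite, is closed under inversion, and contains $1$.
\end{notation}

A \emph{word} means a word over the alphabet $A$. We write $\|w\|$ for the number of letters of $w$, and use the same symbol for a word and the element it represents. A word $w$ \emph{joins $p$ to $q$} if $pw=q$ in $G$. To \emph{pad} a word is to append copies of the letter $1$.

\begin{lem}\label{lem:generators}
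Every word $w$ satisfies $\dist(1,w)\leq(1+\eps)\|w\|$. Every $g\in G$ is represented by a word of length at most $\dist(1,g)+1$.
\end{lem}

\begin{proof}
The first assertion is the triangle inequality. For the second, cut a geodesic from $o$ to $go$ into $\max\{1,\lceil\dist(1,g)\rceil\}$ pieces of length at most $1$. Replace each interior division point by an orbit point within $\eps/2$ of it. Consecutive group elements then differ by an element of $A$.
\end{proof}

A \emph{test function} is a function $f\colon G\to\reals$ of the form $f=\dist(\cdot,y)$, where $y\in G$. Test functions are $1$--Lipschitz, and left translation permutes them.

\section{Moves}\label{sec:moves}

In this section, we specify the two procedures that will be constructed at each scale, and we construct them at scale $1$.

\subsection{Definition and concatenation}

\begin{defn}[Move]\label{defn:move}
Let $r\geq1$ be an integer, let $\tau,\kappa\geq0$, and let $p,z\in G$. A word $s$ is an \emph{$(r,\tau,\kappa)$--move from $p$ towards $z$} if $\|s\|=r$ and every test function $f$ satisfies
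\begin{align}
f(ps)&\leq\max\{f(p),\ f(z)-\tau r+\kappa r\}+\eps r,\tag{M1}\label{M1}\\
f(ps)&\leq\max\{f(p)-r,\ f(z)+\tau r+\kappa r\}+\eps r.\tag{M2}\label{M2}
\end{align}
We call $r$ the \emph{scale}, $\tau$ the \emph{threshold}, and $\kappa$ the \emph{tolerance}.
\end{defn}

Informally, \eqref{M1} forbids $f$ to increase unless $f(z)$ exceeds $f(p)$ by about $\tau r$. Condition \eqref{M2} makes $f$ decrease at full speed if $f(p)$ exceeds $f(z)$ by about $\tau r$. A move from $p$ towards $z$ is the same thing as a move from $1$ towards $p^{-1}z$.

When moves are concatenated, the errors $\eps r$ add up but the tolerances do not:

\begin{lem}[Concatenating moves]\label{lem:concat}
Let $p,z\in G$. Suppose that, for $1\leq i\leq j$, the word $s_i$ is an $(r,\tau,\kappa)$--move from $ps_1\cdots s_{i-1}$ towards $z$. Let $p'=ps_1\cdots s_j$. Then every test function $f$ satisfies:
\begin{enumerate}
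\item\label{item:c1} $f(p')\leq\max\{f(p),\ f(z)-\tau r+\kappa r\}+j\eps r$;
\item\label{item:c2} $f(p')\leq\max\{f(p)-jr,\ f(z)+\tau r+\kappa r\}+j\eps r$;
\item\label{item:c3} $f(p')\leq f(p)+jr+j\eps r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p_i=ps_1\cdots s_i$ and $c=f(z)+\tau r+\kappa r$. If $f(p_i)\leq\max\{f(p)-ir,c\}+i\eps r$, then \eqref{M2} gives
$$f(p_{i+1})\leq\max\{f(p_i)-r,c\}+\eps r\leq\max\{f(p)-(i+1)r,c\}+(i+1)\eps r.$$
This proves \eqref{item:c2} by induction. The same induction with \eqref{M1} proves \eqref{item:c1}. Assertion \eqref{item:c3} follows from Lemma~\ref{lem:generators}.
\end{proof}

\subsection{Moves at the smallest scale}
The next lemma is where injectivity enters.

\begin{lem}[Existence of moves]\label{lem:exist}
For all $z\in G$ and $\tau\geq0$, some letter $s\in A$ is a $(1,\tau,0)$--move from $1$ towards $z$.
\end{lem}

\begin{proof}
Let $\psi\colon\reals\to[-1,1]$ be the odd function with $\psi(u)=\min\{1,\max\{0,u-\tau\}\}$ for $u\geq0$. It is nondecreasing and $1$--Lipschitz, so
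$$\psi(u)+\psi(u')=\psi(u)-\psi(-u')\geq\min\{0,u+u'\}$$
for all $u,u'\in\reals$. For $y\in G$, set
$$\rho(y)=\dist(1,y)+\psi\big(\dist(z,y)-\dist(1,y)\big).$$
The preceding inequality shows that, for all $y,y'\in G$,
$$\rho(y)+\rho(y')\geq\min\{\dist(1,y)+\dist(1,y'),\ \dist(z,y)+\dist(z,y')\}\geq\dist(y,y').$$
By injectivity, there is $x\in X$ with $\dist_X(x,yo)\leq\rho(y)$ for all $y\in G$. Choose $s\in G$ with $\dist_X(so,x)\leq\eps/2$. Then every test function satisfies
$$f(s)\leq f(1)+\psi\big(f(z)-f(1)\big)+\eps.$$
Taking $f=\dist(\cdot,1)$ shows that $s\in A$. Finally, $\psi(u)\leq\max\{0,u-\tau\}$ and $\psi(u)\leq\max\{-1,u+\tau\}$ for all $u$. These two bounds give \eqref{M1} and \eqref{M2}, respectively.
\end{proof}

\subsection{The procedures}

\begin{defn}[Procedures of level $k$]\label{defn:level}
Let $k\geq0$ and $r=M^k$. \emph{Procedures of level $k$} are algorithms $\Move_k$ and $\Short_k$ which satisfy the following for every word $w$ with $\|w\|\leq50r$.
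\begin{itemize}
\item For each $\tau\in\{0,5,26\}$, the word $\Move_k(w,\tau)$ is an $(r,\tau,1)$--move from $1$ towards $w$.
\item The word $\Short_k(w)$ represents the same element as $w$, and has length at most $\dist(1,w)+r$.
\end{itemize}
\end{defn}

For $k=0$ there are finitely many inputs, and suitable outputs exist by Lemmas \ref{lem:exist} and \ref{lem:generators}. So procedures of level $0$ are given by a finite table, which we now fix. We choose $\Short_0(w)$ to be a shortest word representing $w$. This table is all that the algorithm will know about $G$.

The following is the heart of the paper. It is proved in Section~\ref{subsec:induction}.

\begin{prop}[Passing to the next scale]\label{prop:induction}
Given procedures of level $k$, one can construct procedures of level $k+1$, each of which makes at most $10^6M^2$ calls to those of level $k$. Moreover,
$$\|\Short_{k+1}(w)\|\leq\dist(1,w)+21M^k$$
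whenever $\|w\|\leq50M^{k+1}$.
\end{prop}

\section{Ropes}\label{sec:ropes}

Fix $k\geq0$ and procedures $\Move=\Move_k$ and $\Short=\Short_k$ of level $k$. These accept only inputs of bounded size compared to $r=M^k$. The goal of this section is Lemma~\ref{lem:far}, which uses them to compute a move towards a much more distant target.

\begin{notation}[Units]\label{not:units}
In this section and in Section~\ref{subsec:induction}, we measure in units of $r$. That is, we divide $\dist$ and all test functions by $r$, and we write $\ell(w)=\|w\|/r$. Thus:
\begin{itemize}
\item $\Move$ and $\Short$ accept words $w$ with $\ell(w)\leq50$;
\item $\ell(\Short(w))\leq\dist(1,w)+1$ and $\dist(1,w)\leq(1+\eps)\ell(w)$;
\item a move at scale $r$ has $\ell(s)=1$, and the inequalities in Definition~\ref{defn:move} and Lemma~\ref{lem:concat} hold with the factor $r$ deleted.
\end{itemize}
\end{notation}

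\subsection{Slack and passes}

\begin{defn}[Rope, slack, taut]\label{defn:rope}
A \emph{rope of length $m$ from $a$ to $b$} is a word $W=w_1\cdots w_m$ joining $a$ to $b$, where $\ell(w_i)=1$ for each $i$. Its \emph{knots} are the points $x_i=aw_1\cdots w_i$, for $0\leq i\leq m$. Its \emph{slack} is
$$\slack(W)=\sup_f\ \max_{0\leq i\leq m}\Big(f(x_i)-\max\{f(a),f(b)\}\Big),$$
where $f$ ranges over all test functions. The rope is \emph{taut} if $\slack(W)\leq17$.
\end{defn}

So the slack measures how far the knots stray from the balls containing both ends. Each knot lies within $(1+\eps)m/2$ of an end, whence $0\leq\slack(W)\leq m$. The inverse word $W^{-1}$ is a rope from $b$ to $a$ with the same knots and the same slack.

We now describe the basic operation on ropes. One should picture a point $x_i$ walking along the rope, followed by a point $p_i$ on a leash $u_i$.

\begin{defn}[Pass]\label{defn:pass}
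Let $W=w_1\cdots w_m$ be a rope from $a$ to $b$, with $m\leq2000M$. A \emph{pass} over $W$ is either \emph{idle}, or \emph{active with threshold} $\tau\in\{0,5\}$. It has three steps.
\begin{enumerate}
\item Let $u_0$ be the empty word. For $i=1,\dots,m$, compute
$$v_i=u_{i-1}w_i,\qquad s_i=\Move(v_i,26),\qquad u_i=\Short(s_i^{-1}v_i).$$
\item If the pass is idle, let $s$ be the empty word. If it is active, let $s=\Move(u_m^{-1},\tau)$. We call $s$ the \emph{output move}.
\item Let $W'$ be the word $s_1\cdots s_m\,\Short(u_ms)$, padded to the next multiple of $r$ if its length is not already one.
\end{enumerate}
\end{defn}

Write $p_i=as_1\cdots s_i$ and $b'=bs$. By induction, $v_i$ joins $p_{i-1}$ to $x_i$, and $u_i$ joins $p_i$ to $x_i$. Consequently:
\begin{itemize}
\item $s_i$ is an $(r,26,1)$--move from $p_{i-1}$ towards $x_i$;
\item in an active pass, $s$ is an $(r,\tau,1)$--move from $b$ towards $p_m$;
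\item $W'$ is a rope from $a$ to $b'$, whose first knots are $p_0,\dots,p_m$.
\end{itemize}
A pass manipulates only words; the points are named for the sake of the analysis. The next lemma shows, among other things, that all the calls above have admissible inputs.

\begin{lem}[The follower]\label{lem:follower}
In a pass, every input to $\Move$ or $\Short$ has $\ell\leq31$. Moreover, for each $i$, we have $\dist(p_i,x_i)\leq28$, and every test function $f$ satisfies
$$f(p_i)\leq\max\Big\{f(a),\ \max_jf(x_j)-25\Big\}+1.$$
\end{lem}

\begin{proof}
Note that $2\eps m\leq1$. We show by induction that $\dist(p_i,x_i)\leq27+2\eps i$ and $\ell(u_i)\leq29$. Both are clear for $i=0$.

Assume that they hold for $i-1$. Then $\ell(v_i)\leq30$ and $\ell(s_i^{-1}v_i)\leq31$, so the $i^{th}$ calls are admissible. Also $\dist(p_{i-1},x_i)\leq27+2\eps(i-1)+1+\eps$. Applying \eqref{M2} to $s_i$, with $f=\dist(\cdot,x_i)$, we get
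$$\dist(p_i,x_i)\leq\max\{\dist(p_{i-1},x_i)-1,\ 27\}+\eps\leq27+2\eps i\leq28.$$
Hence $\ell(u_i)\leq29$, completing the induction. The inputs $u_m^{-1}$ and $u_ms$ therefore have $\ell\leq30$.

Finally, \eqref{M1} gives $f(p_i)\leq\max\{f(p_{i-1}),f(x_i)-25\}+\eps$ for each $i\geq1$. The last assertion follows by induction, since $\eps m\leq1$.
\end{proof}

\subsection{Tightening}
The follower cuts off the extremes of the old rope. The last part of $W'$, from $p_m$ to $b'$, may put some slack back, but only about half as much, since it can be measured from either of its ends.

\begin{lem}[Passes reduce slack]\label{lem:tighten}
The rope $W'$ produced by any pass has length at most $m+31$, and
$$\slack(W')\leq\max\{17,\ \slack(W)-6\}.$$
In particular, if $W$ is taut, then so is $W'$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:follower}, $\dist(p_m,b')\leq28+1+\eps\leq30$. So $\ell(\Short(u_ms))\leq31$, which gives the bound on the length.

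Let $e=\slack(W)$, fix a test function $f$, and put $h=\max\{f(a),f(b')\}$. Since $\dist(b,b')\leq2$, each knot of $W$ satisfies $f(x_j)\leq h+2+e$. Lemma~\ref{lem:follower} now gives
$$f(p_i)\leq h+\max\{1,\ e-22\}$$
for all $i$. Every other knot of $W'$ is at most $15$ knots away from $p_m$ or from $b'$, and hence is within distance $15(1+\eps)\leq16$ of one of these points. So every knot $x$ of $W'$ satisfies
$$f(x)\leq h+\max\{1,\ e-22\}+16=h+\max\{17,\ e-6\}.\qedhere$$
\end{proof}

\subsection{Moving towards a distant point}
The output move of an active pass is aimed at the follower, which is nearby. When the rope is taut, aiming at the follower is almost as good as aiming at the far end of the rope.

\begin{lem}[Long-range moves]\label{lem:far}
Let $W$ be a taut rope from $a$ to $b$, of length at most $2000M$. Then the output move $s$ of an active pass with threshold $\tau\in\{0,5\}$ is an $(r,\tau,2)$--move from $b$ towards $a$.
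\end{lem}

\begin{proof}
Fix a test function $f$. By tautness, $f(x_j)\leq\max\{f(a),f(b)\}+17$ for all $j$. So Lemma~\ref{lem:follower} yields
\begin{equation}\label{eq:signal}
f(p_m)\leq\max\{f(a)+1,\ f(b)-7\}.
\end{equation}
Recall that $s$ is an $(r,\tau,1)$--move from $b$ towards $p_m$. Combining \eqref{M1} with \eqref{eq:signal}, we obtain
$$f(bs)\leq\max\{f(b),\ f(a)-\tau+2,\ f(b)-6-\tau\}+\eps.$$
Similarly, \eqref{M2} and \eqref{eq:signal} give
$$f(bs)\leq\max\{f(b)-1,\ f(a)+\tau+2,\ f(b)-6+\tau\}+\eps.$$
Since $0\leq\tau\leq5$, the third term can be dropped from each maximum. What remains is the definition of an $(r,\tau,2)$--move from $b$ towards $a$.
\end{proof}

\section{Shortening words}\label{sec:main}

We now prove Proposition~\ref{prop:induction} and deduce Theorem~\ref{thmi:main}.

\subsection{The induction step}\label{subsec:induction}
We keep Notation~\ref{not:units}. The one delicate point is that $\Move_{k+1}$ must observe a threshold of size $\tau M$, whereas Lemma~\ref{lem:far} provides only bounded thresholds. We deal with this by first letting the target retreat towards the starting point for time $\tau M$. Time is measured accurately, so this imposes the large threshold with only a bounded error.

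\begin{proof}[Proof of Proposition~\ref{prop:induction}]
Let $w$ be a word with $\ell(w)\leq50M$, representing $g\in G$. Each of the two procedures will perform at most $60M$ passes, starting from a rope of length at most $50M$. By Lemma~\ref{lem:tighten}, every rope that appears has length at most
$$50M+31\cdot60M\leq2000M,$$
so the results of Section~\ref{sec:ropes} apply throughout.

\textbf{Tightening:} Both procedures begin in the same way. Pad $w$ to a rope from $1$ to $g$ of length at most $50M$, and hence of slack at most $50M$. Perform $10M$ idle passes. By Lemma~\ref{lem:tighten}, the result is a taut rope from $1$ to $g$, and all later ropes are taut as well.

\textbf{Definition of $\Move_{k+1}$:} Let $\tau\in\{0,5,26\}$. After tightening, perform $\tau M$ active passes with threshold $0$. This gives a taut rope from $1$ to some $q\in G$. Invert it, to get a taut rope from $q$ to $1$, and perform $M$ active passes with threshold $5$. Let $\Move_{k+1}(w,\tau)$ be the concatenation $\sigma$ of the output moves of these last $M$ passes. Then $\|\sigma\|=Mr$, and we have used at most $37M$ passes.

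\textbf{$\sigma$ is a move:} Fix a test function $f$. By Lemma~\ref{lem:far}, the point $q$ is reached from $g$ by $\tau M$ consecutive $(r,0,2)$--moves towards $1$. Since $\eps\tau M\leq1$, parts \eqref{item:c2} and \eqref{item:c3} of Lemma~\ref{lem:concat} give
\begin{align}
f(q)&\leq\max\{f(g)-\tau M+1,\ f(1)+3\},\label{eq:q1}\\
f(q)&\leq f(g)+\tau M+1.\label{eq:q2}
\end{align}
By Lemma~\ref{lem:far} again, $\sigma$ consists of $M$ consecutive $(r,5,2)$--moves, starting at $1$, towards $q$. Lemma~\ref{lem:concat}\eqref{item:c1} and \eqref{eq:q1} give
\begin{align*}
f(\sigma)&\leq\max\{f(1),\ f(q)-3\}+\eps M\\
&\leq\max\{f(1),\ f(g)-\tau M-2\}+\eps M.
\end{align*}
Lemma~\ref{lem:concat}\eqref{item:c2} and \eqref{eq:q2} give
\begin{align*}
f(\sigma)&\leq\max\{f(1)-M,\ f(q)+7\}+\eps M\\
&\leq\max\{f(1)-M,\ f(g)+\tau M+8\}+\eps M.
\end{align*}
Since $M\geq8$, these inequalities imply \eqref{M1} and \eqref{M2} at scale $Mr$, with threshold $\tau$ and tolerance $1$. So $\sigma$ is an $(Mr,\tau,1)$--move from $1$ towards $g$, as required.

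\textbf{Collapsing a rope:} Given a rope $w_1\cdots w_m$ from $1$ to $b$, with knots $x_i$, we \emph{try to collapse} it as follows. Let $t_0$ be the empty word, and compute $t_i=\Short(t_{i-1}w_i)$ for $i=1,\dots,m$. Give up as soon as $\ell(t_i)>21$ for some $i$. All inputs have $\ell\leq22$, and $t_i$ represents $x_i$. If the attempt succeeds, then $t_m$ represents $b$ and $\ell(t_m)\leq21$.

The attempt does succeed if the rope is taut and $\dist(1,b)\leq3$. Indeed, taking $f=\dist(\cdot,1)$ in the definition of slack gives $\dist(1,x_i)\leq20$, and so $\ell(t_i)\leq21$, for all $i$.

\textbf{Definition of $\Short_{k+1}$:} After tightening, try to collapse the rope. If this fails, perform an active pass with threshold $0$ and try again, continuing in this way until the first success. Suppose that this occurs after $j$ active passes, with output moves $\sigma_1,\dots,\sigma_j$. The rope then ends at $b_j=g\sigma_1\cdots\sigma_j$, and we have a word $t$ representing $b_j$ with $\ell(t)\leq21$. Let
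$$\Short_{k+1}(w)=t\,(\sigma_1\cdots\sigma_j)^{-1}.$$
This word represents $g$.

\textbf{Termination and length:} Let $D=\dist(1,g)\leq50M(1+\eps)\leq50M+1$, and let $j_0=\max\{0,\lceil D-2\rceil\}$. Then $j_0\leq D$ and $j_0\leq50M$. Suppose that the procedure performs $j_0$ active passes. By Lemma~\ref{lem:far} and Lemma~\ref{lem:concat}\eqref{item:c2}, applied with $f=\dist(\cdot,1)$, we have
$$\dist(1,b_{j_0})\leq\max\{D-j_0,\ 2\}+\eps j_0\leq3.$$
So the next attempt to collapse succeeds. Hence $j\leq j_0$, and at most $60M$ passes are used in total. Moreover,
$$\ell(\Short_{k+1}(w))\leq21+j\leq D+21.$$
In the original units, this is the bound in the statement. Since $21\leq M$, it implies the bound required by Definition~\ref{defn:level}.

\textbf{Counting calls:} A pass makes at most $2\cdot2000M+2\leq4002M$ calls, and an attempt to collapse makes at most $2000M$. There are at most $60M$ passes and at most $51M$ attempts. The total is less than $10^6M^2$.
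\end{proof}

\begin{rem}
The level $k+1$ procedures satisfy Definition~\ref{defn:level} with exactly the same $\eps$ as those of level $k$. This is essential. A loss of a constant factor at each level would restrict us to boundedly many levels.
\end{rem}

\subsection{Proof of the Shortening Theorem}
We return to the original units. Since each of two finite generating sets can be rewritten in the other in linear time, Theorem~\ref{thmi:main} follows from the next statement, applied with $M$ so large that $6/\log_{10}M\leq\alpha$.

\begin{thm}\label{thm:main}
With $M$ and $A$ as in Notation~\ref{not:constants}, there is a deterministic multitape Turing machine with the following property. Given a word of length $n$ over $A$, representing $g$, it outputs a word of length at most $2|g|_A$ representing $g$. It uses time $O(n^{2+6/\log_{10}M})$ and space $O(n)$.
\end{thm}

\begin{proof}
The table of level $0$ and Proposition~\ref{prop:induction} provide procedures of every level. Their description does not depend on $k$ except through $r=M^k$, so they form a single recursive program. Implied constants below may depend on $M$ and $A$.

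\textbf{The algorithm:} Given $w$, let $k\geq0$ be minimal with $\|w\|\leq50M^k$. If $k=0$, output $\Short_0(w)$. Otherwise, replace $w$ by $\Short_k(w)$. If now $\|w\|>50M^{k-1}$, output $w$. If not, decrease $k$ by $1$ and repeat from the test of whether $k=0$.

\textbf{Length of the output:} The output represents $g$. If it comes from $\Short_0$, then it is a shortest word. Otherwise, for some $k\geq1$, the output $w$ satisfies
$$50M^{k-1}<\|w\|\leq\dist(1,g)+21M^{k-1},$$
by Proposition~\ref{prop:induction}. Hence $\|w\|\leq\dist(1,g)+\frac{21}{50}\|w\|$. By Lemma~\ref{lem:generators},
$$\|w\|\leq\tfrac{50}{29}\,\dist(1,g)\leq\tfrac{50}{29}(1+\eps)|g|_A\leq2|g|_A.$$

\textbf{Time and space:} We keep the recursion stack on one tape. A call of level $k+1$ stores a bounded number of words of length $O(M^k)$, some bounded counters, and the number $M^k$ in unary. Between two consecutive calls to level $k$, it performs a bounded number of operations of copying, cutting, inverting, padding, and comparing lengths. Using auxiliary tapes, each of these takes time $O(M^k)$.

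So the time $T_k$ and space $S_k$ used at level $k$ satisfy
$$T_{k+1}\leq10^6M^2\,T_k+O(M^k),\qquad S_{k+1}\leq S_k+O(M^k).$$
It follows that $S_k=O(M^k)$ and
$$T_k=O\big((10^6M^2)^k\big)=O\big((M^k)^{2+6/\log_{10}M}\big).$$
The algorithm makes at most one top-level call at each level. The highest level $k$ satisfies $M^k=O(n)$. Summing the resulting geometric series completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cori:hhg}]
By Theorem~\ref{thm:hhp}, the group $G$ is a finitely generated subgroup of a coarsely injective group. Rewrite the input in the generators of the latter, apply Theorem~\ref{thmi:main}, and check whether the output is empty.
\end{proof}

\subsection{Application to the conjugacy problem}
We use the following result of Lang \cite[Proposition 3.8]{Lan13}. In an injective space, one can choose constant speed geodesics $\gamma_{xy}\colon[0,1]\to X$ from $x$ to $y$, equivariantly under all isometries, so that
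$$\dist_X(\gamma_{xy}(t),\gamma_{x'y'}(t))\leq(1-t)\,\dist_X(x,x')+t\,\dist_X(y,y').$$

\begin{proof}[Proof of Corollary~\ref{cori:conj}]
Let $u,v$ be words over $A$ of length at most $n$. Consider the graph whose vertices are the words of length at most $2n+2$, with $w$ adjacent to $w'$ if $a^{-1}wa=w'$ in $G$ for some $a\in A$. If $u$ and $v$ lie in the same component, then they are conjugate.

Conversely, suppose that $h^{-1}uh=v$, and let $\gamma=\gamma_{o,ho}$. Then, for all $t$,
$$\dist_X(\gamma(t),u\gamma(t))\leq\max\{\dist(1,u),\dist(1,v)\}\leq(1+\eps)n.$$
As in Lemma~\ref{lem:generators}, choose $1=h_0,\dots,h_j=h$, with $j\geq1$, so that $h_{i-1}^{-1}h_i\in A$ and each $h_io$ is within $\eps/2$ of $\gamma$. Then $\dist(1,h_i^{-1}uh_i)\leq(1+\eps)n+\eps$. By Lemma~\ref{lem:generators}, each $h_i^{-1}uh_i$ is represented by a vertex of the graph. So $u$ and $v$ lie in the same component.

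The graph has $2^{O(n)}$ vertices. By Theorem~\ref{thm:main}, adjacency can be tested in polynomial time and linear space. Breadth-first search now gives the time bound, and Savitch's algorithm \cite{Sav70} gives the space bound.
\end{proof}

\section{A lower bound in products of trees}\label{sec:lower}

In this section, we prove Theorem~\ref{thmi:lower}. Notation from Sections \ref{sec:moves}--\ref{sec:main} is no longer in force.

The \emph{randomized Strong Exponential Time Hypothesis} asserts that there is no $\beta>0$ such that, for every $k$, satisfiability of $k$--CNF formulas in $m$ variables can be decided by a bounded-error randomized algorithm in time $O(2^{(1-\beta)m})$. In the \emph{orthogonal vectors problem}, one is given $u_1,\dots,u_N,v_1,\dots,v_N\in\{0,1\}^D$. One must decide whether some $u_i$ and some $v_j$ have disjoint supports, in which case we write $u_i\perp v_j$.

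\begin{thm}[Williams \cite{Wil05}]\label{thm:williams}
Suppose that, for some $\beta>0$, the orthogonal vectors problem has a bounded-error randomized algorithm running in time $N^{2-\beta}D^{O(1)}$. Then the randomized Strong Exponential Time Hypothesis is false.
\end{thm}

We will encode the vectors $u_i$ in a horizontal word and the vectors $v_j$ in a vertical word. The rectangle spanned by these words then compares every $u_i$ with every $v_j$. The construction uses the correspondence between automata and square complexes \cite{GM05}, a linear rule over $\FF$ of the kind that appears in \cite{BDR16}, and Barrington's method of computing with commutators \cite{Bar89}. The last of these was applied to word problems of automaton groups in \cite{WW23}.

\subsection{The group}
Let $H$ be the alternating group on five letters. In exponents, we identify $\FF$ with $\{0,1,2\}$. Let $\Gamma$ be the group with \emph{horizontal} generators $s_{a,c}$, for $a\in\FF$ and $c\in H$; \emph{vertical} generators $t_b$ and $y_h$, for $b\in\FF$ and $h\in H$; and relations
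$$s_{a,c}\,t_b=t_{a-b}\,s_{a+b,c},\qquad s_{a,c}\,y_h=y_{c^ah}\,s_{a,c}.$$

\begin{lem}\label{lem:lattice}
The group $\Gamma$ acts freely and cocompactly on a product of two regular trees, and is an HHG. The vertical generators freely generate a free subgroup.
\end{lem}

\begin{proof}
Each relation has the form $st=t's'$, with $s,s'$ horizontal and $t,t'$ vertical. Each of the pairs $(s,t)$, $(s',t)$, $(s,t')$, $(s',t')$ takes every possible value exactly once as we range over the relations. For the first family, this holds because any two of the linear forms $a,b,a+b,a-b$ are independent over $\FF$. For the second, it holds because $h\mapsto c^ah$ is a bijection.

So the presentation complex is a one-vertex square complex whose link is the complete bipartite graph on the horizontal and vertical half-edges. Its universal cover is therefore a product of two regular trees, with the vertical edges parallel to one factor \cite{Wis07}. A nonempty reduced vertical word traces a reduced path in that factor, and so is nontrivial. Finally, a product of two trees has a factor system, so $\Gamma$ is an HHG by \cite{BHS17}.
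\end{proof}

\subsection{Reading coordinates}
Fix $D\geq1$, and let $R=\FF[x]/(x^D)$. For $Z=\sum_{i<D}Z_ix^i\in R$ and $h\in H$, define
$$\lambda(Z)=\sum_iZ_i,\qquad t_Z=t_{Z_0}\cdots t_{Z_{D-1}},\qquad V(Z,h)=t_Z\,y_h\,t_Z^{-1}.$$
Let $\varphi=x(1-x)^{-1}-1$, which is a unit of $R$.

\begin{lem}\label{lem:action}
For all $c,h\in H$ and $Z\in R$, we have
$$s_{0,c}\,V(Z,h)\,s_{0,c}^{-1}=V(\varphi Z,\ c^{\lambda(Z)}h).$$
\end{lem}

\begin{proof}
Push $s_{0,c}$ through $t_Z$ from left to right. On reaching the letter $t_{Z_i}$, its first index is $Z_0+\dots+Z_{i-1}$. So that letter is replaced by the one with index $Z_0+\dots+Z_{i-1}-Z_i$, which is the $i^{th}$ coefficient of $\varphi Z$. Thus $s_{0,c}t_Z=t_{\varphi Z}s_{\lambda(Z),c}$, and consequently $s_{\lambda(Z),c}t_Z^{-1}=t_{\varphi Z}^{-1}s_{0,c}$. Combine these two identities with the relation $s_{\lambda(Z),c}\,y_h=y_{c^{\lambda(Z)}h}\,s_{\lambda(Z),c}$.
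\end{proof}

Let $\xi_k(Z)=\lambda(\varphi^kZ)$, for $0\leq k<D$.

\begin{lem}\label{lem:coordinates}
The linear map $(\xi_0,\dots,\xi_{D-1})\colon R\to\FF^D$ is bijective.
\end{lem}

\begin{proof}
Suppose that $Z$ is in the kernel. The elements $(\varphi+1)^k=x^k(1-x)^{-k}$, for $0\leq k<D$, form a basis of $R$. Hence $\lambda$ vanishes on the ideal $RZ$. Every nonzero ideal of $R$ contains $x^{D-1}$, and $\lambda(x^{D-1})=1$. So $Z=0$.
\end{proof}

Call $Z$ \emph{Boolean} if $\xi_k(Z)\in\{0,1\}$ for all $k$.

\begin{lem}[Computing conjunctions]\label{lem:and}
Let $I\subseteq\{0,\dots,D-1\}$ be nonempty, and let $c\in H$ be a $3$--cycle. One can construct, in time polynomial in $D$, a horizontal word $U_I(c)$ of length at most $8D^3$ such that
$$U_I(c)\,V(Z,h)\,U_I(c)^{-1}=V\Big(Z,\ c^{\prod_{k\in I}\xi_k(Z)}\,h\Big)$$
for all Boolean $Z$ and all $h\in H$.
\end{lem}

\begin{proof}
For $I=\{k\}$, let $U_I(c)=s_{0,1}^{-(k+1)}\,s_{0,c}\,s_{0,1}^{k}$, where the second index $1$ is the identity of $H$. This word has length at most $2D$, and has the required property by Lemma~\ref{lem:action}.

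If $|I|>1$, split $I$ into sets $I_1,I_2$ whose sizes differ by at most one. The commutator of $(1\,2\,3)$ and $(3\,4\,5)$ is a $3$--cycle, and all $3$--cycles in $H$ are conjugate. So $c=[c_1,c_2]$ for some $3$--cycles $c_1,c_2$. Let
$$U_I(c)=[U_{I_1}(c_1),U_{I_2}(c_2)].$$
This has the required property, because $[c_1^{e_1},c_2^{e_2}]=c^{e_1e_2}$ for $e_1,e_2\in\{0,1\}$. Its length is at most $2D\cdot4^{\lceil\log_2|I|\rceil}\leq8D^3$.
\end{proof}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thmi:lower}]
Consider an instance $u_1,\dots,u_N,v_1,\dots,v_N$ of the orthogonal vectors problem. By adding a coordinate in which every $u_i$ is $1$ and every $v_j$ is $0$, we may assume that each $u_i$ has nonempty support $I_i$.

Using Lemma~\ref{lem:coordinates} and linear algebra, find $Z^{(j)}\in R$ with $\xi_k(Z^{(j)})=1-v_j(k)$ for all $k$. Each $Z^{(j)}$ is Boolean, and $\prod_{k\in I_i}\xi_k(Z^{(j)})=1$ exactly when $u_i\perp v_j$. Fix a $3$--cycle $c$, choose a subset $J\subseteq\{1,\dots,N\}$ uniformly at random, and set
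$$U=\prod_{i\in J}U_{I_i}(c),\qquad V=\prod_{j=1}^NV(Z^{(j)},1).$$
The word $[U,V]$ has length $O(ND^3)$, and can be written down in time $ND^{O(1)}$.

Let $n_j$ be the number of $i\in J$ with $u_i\perp v_j$. By Lemma~\ref{lem:and},
$$UVU^{-1}=\prod_{j=1}^NV(Z^{(j)},c^{n_j}).$$
The right-hand side lies in the free subgroup from Lemma~\ref{lem:lattice}. Killing the free generators $t_b$ sends it to the positive word $y_{c^{n_1}}\cdots y_{c^{n_N}}$. It follows that $[U,V]=1$ if and only if every $n_j$ is divisible by $3$.

If there is no orthogonal pair, then every $n_j$ is zero, so $[U,V]=1$. If $u_i\perp v_j$, then changing whether $i$ belongs to $J$ changes $n_j$ by one. In that case, $[U,V]\neq1$ with probability at least $1/2$.

Now suppose that the word problem in $\Gamma$ is solvable in time $O(n^{2-\beta})$, where we may assume $0<\beta\leq1$. Running the above test twice solves the orthogonal vectors problem in time $N^{2-\beta}D^{O(1)}$, with error probability at most $1/4$. Theorem~\ref{thm:williams} completes the proof.
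\end{proof}

\end{document}
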